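\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\singsupp}{\operatorname{sing\,supp}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{cor}[theo]{{\sc Corollary}}
\newtheorem{lem}[theo]{{\sc Lemma}}
\newtheorem{prop}[theo]{{\sc Proposition}}

\title{Inverse spectral problem for the symplectic capacity of a convex energy surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the symplectic capacity of a positively curved energy surface in $\R^{2n}$ is determined by the semiclassical spectrum. The reason is that the closed orbits of least action never cancel in the Gutzwiller trace formula. This holds in every dimension, and the orbits may be degenerate, non-isolated and of different periods. The proof writes the trace as an oscillatory integral whose phase is Clarke's dual action.
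\end{abstract}

\section{Introduction}

Trace formulae \cite{Gu, BB, CdV, DG} express the oscillations in the spectrum of a quantum Hamiltonian through the closed orbits of the classical one. In general they give only an inclusion, the Poisson relation: each frequency of oscillation is the action of a closed orbit. Whether a given action really occurs is another matter, since several orbits may share it and their contributions may cancel. For the occurrence of such cancellations see \cite{KV}. The inclusion does not even say that there is any oscillation at all.

The purpose of this article is to settle this non-vanishing problem for positively curved energy surfaces. Such a surface always carries a closed orbit \cite{W, R}, and we show that the spectrum always detects one. More precisely, it detects the least action of a closed orbit. This number is the Ekeland--Hofer--Zehnder capacity of the enclosed body \cite{EH, HZ}.

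Let $P=\Op(p)$ be the semiclassical Weyl quantization of a real, $h$-independent function $p\in C^\infty(\R^{2n})$, and fix an energy $E$. We say that $p$ belongs to the class ${\mathcal C}_E$ if:
\begin{itemize}
\item[(i)] $p$ is bounded below, $p+i$ is elliptic in the symbol class of some order function (see \cite{DS}, Chapters 7--8), and $\liminf_{|z|\to\infty}p(z)>E$;
\item[(ii)] $E$ is a regular value of $p$, the set $K=\{p\le E\}$ is non-empty and convex, and $\Sigma=\partial K$ has positive definite second fundamental form.
\end{itemize}
The first condition is the usual one for the functional calculus. It provides $\epsilon_0>0$ such that $\{p\le E+\epsilon_0\}$ is compact and such that, for small $h$, the spectrum of $P$ below $E+\epsilon_0$ consists of $O(h^{-n})$ eigenvalues $E_1(h)\le E_2(h)\le\cdots$. We put
$$c(K)=\min\Big\{\oint_\gamma \xi\cdot dx:\ \gamma \mbox{ a closed orbit of $p$ on }\Sigma\Big\},$$
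and we call a closed orbit {\it minimal} if its action is $c(K)$. The periods of the minimal orbits form a compact subset of $(0,\infty)$. Let $\Gamma\subset\Sigma$ be the union of the minimal orbits.

Take $\chi\in C_0^\infty((-\infty,E+\epsilon_0))$ equal to $1$ near $E$. For real $g\in C_0^\infty((0,\infty))$ and $k=1/h$, the regularized trace is
\begin{equation}\label{Z}
Z_g(k)=\sum_j\chi(E_j(h))\,\rho\Big(\frac{E_j(h)-E}{h}\Big),\qquad \rho(y)=\int g(t)e^{-ity}\,dt .
\end{equation}
There is no Weyl term, because $g$ vanishes near $t=0$. The frequencies of $Z_g$ are the singularities of the tempered distribution
$$T_g(s)=\int_{k_0}^\infty e^{-iks}Z_g(k)\,dk ,$$
where $k_0$ is large. A change of $\chi$ alters $Z_g$ by $O(k^{-\infty})$, so $T_g$ is independent of $\chi$ and $k_0$ modulo smooth functions. We write $\widehat w(k)=\la w,e^{iks}\ra$ for the Fourier transform in $s$.

The main result is the following.

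\begin{theo}\label{MAIN}
Let $p\in{\mathcal C}_E$, and let $g$ be positive at the periods of all minimal orbits. Then
$$c(K)=\min\,\singsupp T_g .$$
Moreover, suppose that $\Gamma$ has positive $m$-dimensional Hausdorff measure for some real $m\ge1$; this always holds for $m=1$. Then for every real $\psi\in C_0^\infty(\R)$ which equals $1$ near $c(K)$ and is supported sufficiently close to $c(K)$,
\begin{equation}\label{LOWER}
\limsup_{k\to+\infty}\ k^{-(m-1)/2}\,\big|\widehat{\psi T_g}(k)\big|>0 .
\end{equation}
In particular $Z_g(k)$ is not $o(k^{(m-1)/2})$, and it never tends to zero.
\end{theo}

The exponent is that of a clean $m$-dimensional family of closed orbits, so it cannot be increased. The theorem has the following inverse spectral consequence.

\begin{cor}\label{INV}
Let $p,p'\in{\mathcal C}_E$, with convex bodies $K,K'$. Suppose that, for some small $\epsilon>0$, we have $E_j(h)-E_j'(h)=o(h^{n+1})$ uniformly over the $j$ for which one of the two eigenvalues is at most $E+\epsilon$. Then $c(K)=c(K')$.
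\end{cor}

Weyl's law gives the volume of $K$. Hence the spectrum also determines the systolic ratio $c(K)^n/(n!\operatorname{Vol}K)$. The main example is a Schr\"odinger operator.

\begin{cor}\label{SCH}
Let $P=-h^2\Delta+V$ satisfy {\rm (i)}, with $E>\min V$. Suppose that $\{V\le E\}$ is convex and that the Hessian of $V$ is positive definite there. Then the eigenvalues near $E$ determine the least action of a periodic motion of energy $E$.
\end{cor}

Let us compare this with earlier work. The semiclassical trace formula is proved under non-degeneracy or clean intersection hypotheses in \cite{GU, BU, M, PU, CRR}. It shows that an action is spectral when it belongs to a single non-degenerate orbit, and more generally when the sum of the leading coefficients is known not to vanish. Petkov--Popov \cite{PP} dispense with cleanness and describe the term of top order $h^{1-n}$, which sees sets of closed orbits of positive measure. Isolated degenerate orbits are studied in \cite{P}. Closest in spirit is the work of Marvizi--Melrose \cite{MM} and Hezari--Zelditch \cite{HeZ} on convex plane billiards. There a part of the trace is reduced to a one-dimensional oscillatory integral with positive amplitude, and this cannot be negligible at an extreme value of its phase (cf.\ Soga \cite{S}). We know of no earlier result which gives a non-zero frequency for every positively curved energy surface when $n\ge2$.

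We now outline the proof. As in Balian--Bloch \cite{BB} and Colin de Verdi\`ere \cite{CdV}, we write the trace as one integral over closed polygons, instead of as a sum over orbits. Here the polygons lie in phase space and are taken modulo translation. This is the `chord representation' of Ozorio de Almeida \cite{OdA}. In \S\ref{DUAL} we introduce a finite-dimensional version of Clarke's dual action \cite{C}, and in \S\ref{POISSON} we show that it is the phase of this integral. Up to one overall constant the principal amplitude is positive at all minimal orbits, so no Maslov indices have to be compared. In \S\ref{PHASE} we prove that, near the minimal orbits, the phase has a non-degenerate maximum in the direction of dilation, and that what remains after eliminating this direction is at least $c(K)$. This rests on Clarke's isoperimetric inequality. An oscillatory integral with non-negative phase can be continued to imaginary $k$, where it can be bounded from below by positivity. This is done in \S\ref{ASYMP}, and the proof is completed in \S\ref{RECOVER}.

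We close with the limits of the result. It concerns the least action only, and we do not know whether the higher Ekeland--Hofer capacities are spectral invariants. Positive curvature is used in an essential way. The theorem also says nothing about billiards or about Laplacians on closed manifolds.

\section{Closed orbits and the dual action}\label{DUAL}

\subsection{Clarke's inequality}

Write $z=(x,\xi)$ and $J(x,\xi)=(\xi,-x)$, so that Hamilton's equation is $\dot z=J\nabla p(z)$. The action of a closed curve $\zeta$ is
$$A(\zeta)=\oint_\zeta\xi\cdot dx=\frac12\int\la J\zeta,\dot\zeta\ra\,dt .$$
Translations of $\R^{2n}$ are unitarily implemented, so we may assume that $0$ is an interior point of $K$. The support function $H_K(v)=\max_{w\in K}\la w,v\ra$ is then positive for $v\neq0$. A closed orbit on $\Sigma$ has action $\frac12\int\la z,\nabla p\ra\,dt$, which lies between two fixed positive multiples of its period.

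Clarke's dual action principle (\cite{C}; see also \cite{HZ}, \S 1.5, and \cite{AO}) states that
$$c(K)=\min\Big\{\frac14\int_0^1H_K(J^{-1}\dot\zeta)^2\,dt:\ \zeta\in W^{1,2}(\R/{\mathbb Z},\R^{2n}),\ A(\zeta)=1\Big\}.$$
After scaling and reparametrization it gives
\begin{equation}\label{CLARKE}
\Big(\int H_K(J^{-1}\dot\zeta)\,dt\Big)^2\ \ge\ 4\,c(K)\,A(\zeta)
\end{equation}
for each piecewise smooth closed curve with non-vanishing velocity.

\subsection{A convex defining function}

By (ii), the Hessian $p''$ is positive definite on the tangent spaces of $\Sigma$. Choose $M>0$ such that $p''+M\,dp\otimes dp>0$ on $\Sigma$. Let $f\in C_0^\infty((-\infty,E+\epsilon_0))$ be real and equal to $(e^{M(\lambda-E)}-1)/M$ for $\lambda$ near $E$, and put
$$q=f\circ p\in C_0^\infty(\R^{2n}).$$
On $\Sigma$ we have $q=0$, $\nabla q=\nabla p$ and $q''>0$. The Hamilton flow $\Phi^r$ of $q$ thus agrees on $\Sigma$ with that of $p$.

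Let $\cU=\{|p-E|<\epsilon_1\}$. We take $\epsilon_1$ so small that the zero set of $q$ in $\cU$ is $\Sigma$ and that, on a neighborhood of $\overline{\cU}$, we have $q''>0$, the map $\nabla q$ is injective, and
\begin{equation}\label{FENCHEL}
\la z,\nabla q(z)\ra-q(z)\ \ge\ H_K(\nabla q(z)).
\end{equation}
Injectivity can be arranged because $\nabla q$ is a local diffeomorphism near $\Sigma$ and the Gauss map of $\Sigma$ is injective. To see (\ref{FENCHEL}), let $w\in\Sigma$ be the point whose outer normal has the direction of $\nabla q(z)$. Then $H_K(\nabla q(z))=\la w,\nabla q(z)\ra$. If $z$ is close to $\Sigma$, then $w$ is close to $z$, so $q$ is convex on the segment joining them. Hence $0=q(w)\ge q(z)+\la\nabla q(z),w-z\ra$.

\subsection{Short arcs}

Consider an arc $z(r)=\Phi^r(z)$, $0\le r\le\tau$. We attach to it the quantities
\begin{align*}
y&=\tfrac12(z+z(\tau)), & u&=J^{-1}(z(\tau)-z)=\int_0^\tau\nabla q(z(r))\,dr,\\
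a&=\tfrac12\int_0^\tau\la z(r)-z,\nabla q(z(r))\ra\,dr, & L&=\int_0^\tau\big(\la z(r),\nabla q(z(r))\ra-q(z)\big)\,dr .
\end{align*}
Thus $Ju$ is the chord of the arc and $y$ is its midpoint. The function $v=u/\tau$ is smooth in $(\tau,z)$ and equals $\nabla q(z)$ at $\tau=0$. Fix $\tau_0>0$ so small that, for $0\le\tau\le\tau_0$, the map $z\mapsto y$ is a diffeomorphism of $\R^{2n}$ and $z\mapsto v$ is an embedding of a neighborhood of $\overline\cU$. An arc in $\cU$ is then determined by $(\tau,u)$. We have
\begin{equation}\label{SMOOTH}
L=\tau\,\tilde L(\tau,v),\qquad a=\tau^2\,\tilde a(\tau,v),
\end{equation}
where $\tilde L,\tilde a$ are smooth, with bounded derivatives up to $\tau=0$.

Let $S(\tau,y)$ be the solution of
\begin{equation}\label{HJ}
\partial_\tau S=q(y+\tfrac12J\nabla_yS),\qquad S(0,y)=0,\qquad 0\le\tau\le\tau_0 .
\end{equation}

\begin{lem}\label{ARC}
We have $\nabla_yS=u$, $\partial_\tau S=q(z)$ and $S=\tau q(z)-a$. If $\tau_0$ is small, then $S''_{yy}>0$ for arcs in $\cU$ with $\tau>0$. The Legendre transform $S^*(\tau,u)=\la u,y\ra-S(\tau,y)$ satisfies
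$$S^*=L-a,\qquad \nabla_uS^*=y,\qquad \partial_\tau S^*=-q(z).$$
\end{lem}

\begin{proof}
Equation (\ref{HJ}) is the Hamilton--Jacobi equation for the phase $-S$ and the Hamiltonian $q(y-\frac12J\eta)$. Its characteristics satisfy $\dot y=\frac12J\nabla q$ and $\dot\eta=-\nabla q$. Along the one which starts at $(z,0)$ we therefore have $y-\frac12J\eta=z(\tau)$ and $y+\frac12J\eta=z$. So $y$ is the midpoint, $\nabla_yS=-\eta=u$ and $\partial_\tau S=q(z)$. Along this characteristic,
$$\frac{dS}{d\tau}=q(z)+\tfrac12\la u,J\nabla q(z(\tau))\ra=q(z)-\tfrac12\la Ju,\nabla q(z(\tau))\ra=q(z)-\frac{da}{d\tau},$$
which gives the formula for $S$. Also $S''_{yy}=\partial u/\partial y=\tau(q''(z)+O(\tau))$. Finally, $y=z+\frac12Ju$ implies $\la u,y\ra=\la u,z\ra$, so $L=2a+\la u,y\ra-\tau q(z)=S^*+a$. The derivatives of $S^*$ are those of any Legendre transform.
\end{proof}

\subsection{The functional on polygons}

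Fix $t_0>\max\supp g$ and an integer $N\ge\max(2,t_0/\tau_0)$, and write $\tau=t/N$. Let $\cP_N$ be the set of $(t,u_1,\dots,u_N)$ such that $0<t<t_0$, $\sum u_j=0$, and each $Ju_j$ is the chord of an arc $z_j(r)$, $0\le r\le\tau$, in $\cU$. It is an open subset of a vector space of dimension $d+1$, where
$$d=2n(N-1).$$
The points $w_j=\sum_{l\le j}Ju_l$ are the vertices of a closed polygon, with $w_0=w_N=0$. Its action is
$$A_0(u)=\frac12\sum_{l<j}\la Ju_l,u_j\ra .$$
We define
\begin{equation}\label{PSI}
\Psi(t,u)=\sum_{j=1}^NS^*(\tau,u_j)-A_0(u).
\end{equation}
The translated arcs $w_{j-1}+z_j(r)-z_j(0)$ fit together to form a closed curve $\zeta$. Put
$$\cL=\sum_jL_j,\qquad \cA=A(\zeta)=A_0(u)+\sum_ja_j .$$
On the $j$th arc we have $J^{-1}\dot\zeta=\nabla q(z_j(r))$. So Lemma \ref{ARC}, (\ref{FENCHEL}) and (\ref{CLARKE}) give
\begin{equation}\label{ISO}
\Psi=\cL-\cA,\qquad \cL^2\ge4\,c(K)\,\cA\qquad\mbox{on }\cP_N .
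\end{equation}

\begin{lem}\label{CRIT}
A point of $\cP_N$ is critical for $\Psi$ if and only if the arcs $z_1,\dots,z_N$ are the consecutive pieces of a closed orbit of period $t$ on $\Sigma$. At such a point $\cL=2\cA$, and $\Psi=\cA$ is the action of the orbit.
\end{lem}

\begin{proof}
When $\sum u_l=0$ we have $\nabla_{u_j}A_0=\frac12(w_{j-1}+w_j)$. Hence $\Psi$ is critical in $u$ exactly when
$$y_j-\tfrac12(w_{j-1}+w_j)=z_j(0)-w_{j-1}$$
is independent of $j$. This says that $z_j(\tau)=z_{j+1}(0)$ for all $j$ modulo $N$. In that case $q$ has one value on all the arcs, and $\partial_t\Psi$ is minus this value. If it is zero, then $\cL=\int\la z,\nabla q\ra\,dr$ is twice the action of the orbit. The curve $\zeta$ is a translate of the orbit, so it has the same action.
\end{proof}

\section{Poisson relation}\label{POISSON}

We call $b(\cdot,h)$ a {\it real symbol} if it has an expansion $b\sim\sum_{j\ge0}(ih)^jb_j$ with real smooth coefficients $b_j$. Products of real symbols are real. The method of stationary phase with a real non-degenerate phase also preserves this property, apart from the overall power of $h$ and the signature factor. Indeed its $j$th term is $(ih)^j$ times a differential operator with real coefficients (\cite{H}, Theorem 7.7.5). Nothing below requires uniformity in $N$.

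\subsection{Reduction to the convex Hamiltonian}

We use the functional calculus of Helffer--Robert (\cite{HR}; \cite{DS}, Chapter 8). For $F\in C_0^\infty((-\infty,E+\epsilon_0))$, the Weyl symbol of $F(P)$ has an expansion in powers of $h$ in the Schwartz class. Its leading term is $F\circ p$, and all its terms are supported in $p^{-1}(\supp F)$. Reversing the sign of $h$ reverses the order of the Moyal product. Hence the formal inverse of $p-\lambda$ is even in $h$, and so is the expansion of $F(P)$. If $F$ is real, then $F(P)$ is self-adjoint, and its symbol is therefore real in the above sense. Put $Q=f(P)$, and denote its symbol by $q_h\sim q+h^2q_2+\cdots$.

Since the choice of $\chi$ is immaterial, we take $\chi=\chi_1^N$. Here $\chi_1$ is real, equals $1$ near $E$, and has small support in $(E-\epsilon_1,E+\epsilon_1)$.

\begin{lem}\label{RED}
There is a real symbol $g_h(t)$, supported in $\supp g$ and with leading term $g$, such that
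$$Z_g(k)=\int g_h(t)\,\Tr\,U(t/N)^N\,dt+O(h^\infty),\qquad U(\tau)=\chi_1(P)e^{-i\tau Q/h}.$$
\end{lem}

\begin{proof}
On $\supp\chi$ we have $\lambda-E=\kappa(f(\lambda))$, where $\kappa(x)=M^{-1}\log(1+Mx)$. For $|hy|$ small, $|\kappa(hy)/h|\ge|y|/2$, and the $h$-derivatives of $\kappa(hy)/h$ are bounded by powers of $|y|$. As $\rho$ is a Schwartz function, Taylor's formula in $h$ gives
$$\rho(\kappa(hy)/h)=\sum_{j<l}h^j\rho_j(y)+O(h^l),$$
uniformly for $|hy|$ small. Here $\rho_0=\rho$, and $\rho_j$ is a real linear combination of the functions
$$y^{j+b}\rho^{(b)}(y)=(-i)^{j+2b}\int\partial_t^{j+b}(t^bg)\,e^{-ity}\,dt,\qquad 0\le b\le j .$$
So $h^j\rho_j$ is the transform of $(ih)^jg_j$, with $g_j$ real and supported in $\supp g$. Let $g_h$ be an asymptotic sum of these terms. Put $y=f(E_j)/h$ and sum over the $O(h^{-n})$ eigenvalues in $\supp\chi$.
\end{proof}

\subsection{The propagator for short times}

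The Weyl translations $W(u)=\Op(e^{-i\la u,z\ra/h})$ satisfy
\begin{equation}\label{WEYL}
W(u_N)\cdots W(u_1)=e^{-iA_0(u)/h}\,W(u_1+\dots+u_N),
\end{equation}
where $A_0$ is given by the same formula as before. For $b\in C_0^\infty(\R^{2n})$ we also have
\begin{equation}\label{TRW}
\Tr\int b(u)W(u)\,du=(2\pi h)^n\,b(0).
\end{equation}

\begin{lem}\label{CHORD}
For $\tau$ in a compact subset of $(0,\tau_0]$,
$$U(\tau)=(2\pi ih)^{-n}\int e^{iS^*(\tau,u)/h}\,b(\tau,u,h)\,W(u)\,du+O(h^\infty)$$
in Hilbert--Schmidt norm. Here $b$ is a real symbol, compactly supported in the set of $(\tau,u)$ which come from arcs in $\cU$. Its leading term is positive for arcs in $\Sigma$.
\end{lem}

\begin{proof}
Weyl quantization identifies $L^2(\R^{2n})$ with the Hilbert--Schmidt operators, up to a power of $h$ in the norm. Left multiplication by $Q$ becomes the self-adjoint operator on $L^2(\R^{2n}_y)$ with Weyl symbol $q_h(y-\frac12J\eta)$. The symbol of $U(\tau)$ solves the Schr\"odinger equation for this operator, and its initial value is the symbol of $\chi_1(P)$.

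The eikonal equation is (\ref{HJ}), and there are no caustics for $\tau\le\tau_0$. The WKB construction and Duhamel's formula show that the symbol of $U(\tau)$ is
$$e^{-iS(\tau,y)/h}\sigma(\tau,y,h)+O_{L^2}(h^\infty).$$
Since $q_h$ is a real symbol, the transport equations for the coefficients of $(ih)^j$ in $\sigma$ are real. Hence $\sigma$ is a real symbol, supported at the midpoints of arcs in $p^{-1}(\supp\chi_1)$. There is no subprincipal term, so $\sigma_0=\chi_1(p(z))\,|\det\partial y/\partial z|^{-1/2}$.

The coefficient of $W(u)$ is the Fourier transform
$$(2\pi h)^{-2n}\int e^{i(\la u,y\ra-S(\tau,y))/h}\sigma(\tau,y,h)\,dy .$$
By Lemma \ref{ARC} the phase has at most one critical point on the support of $\sigma$. Its Hessian there is negative definite, and its value is $S^*(\tau,u)$. Stationary phase gives the stated form, with $b_0=\sigma_0(\det S''_{yy})^{-1/2}$. For $u$ away from the image of $\supp\sigma$ under $\nabla_yS$, the integral is $O(h^\infty(1+|u|)^{-\infty})$. Plancherel's theorem now gives the error estimate.
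\end{proof}

\subsection{The trace as an integral over polygons}

\begin{prop}\label{TRACE}
There is a constant $C_N\ne0$ such that
\begin{equation}\label{INT}
Z_g(k)=C_N\,k^{d/2}\int_{\cP_N}e^{ik\Psi(t,u)}B(t,u,1/k)\,dt\,du+O(k^{-\infty}).
\end{equation}
Here $B$ is a real symbol with compact support in $\cP_N$. At each critical point of $\Psi$, its leading term is a positive multiple of $g(t)$.
\end{prop}

\begin{proof}
Insert Lemma \ref{CHORD} in Lemma \ref{RED}. Each of the $N\ge2$ factors has Hilbert--Schmidt norm $O(h^{-n/2})$, so the errors contribute $O(h^\infty)$ to the trace. Now apply (\ref{WEYL}) and (\ref{TRW}). We obtain (\ref{INT}) with $du=du_1\cdots du_{N-1}$ and $B=g_h(t)\prod_jb(t/N,u_j,h)$.
\end{proof}

Consider any integral of the form (\ref{INT}). Its Fourier transform over $k\ge k_0$ is smooth near each $s_0$ which is not a critical value of $\Psi$ on the support of the amplitude. To see this, integrate by parts in $(t,u)$ where $\Psi$ is near $s_0$, and in $k$ elsewhere. By Lemma \ref{CRIT} we recover the Poisson relation.

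\begin{cor}\label{PR}
Each point of $\singsupp T_g$ is the action of a closed orbit on $\Sigma$. In particular $\singsupp T_g\subset[c(K),\infty)$.
\end{cor}

\section{The phase near the minimal orbits}\label{PHASE}

From now on $g$ is as in Theorem \ref{MAIN}, and $c=c(K)$. Let $\cM\subset\cP_N$ be the set of critical points of $\Psi$ with critical value $c$. By Lemma \ref{CRIT} it consists of the minimal orbits with a marked initial point, and it is compact. The smooth map $(t,u)\mapsto z_1(0)$ sends $\cM$ onto $\Gamma$. So $\cM$ has positive $m$-dimensional Hausdorff measure if $\Gamma$ does.

Let $\delta_r(t,u)=(e^rt,e^ru)$ be the dilation flow, and let $R$ be its generator.

\begin{prop}\label{RIDGE}
Let $N$ be sufficiently large. There are a hypersurface $Y\subset\cP_N$ containing $\cM$ and a number $r_0>0$ such that:
\begin{itemize}
\item[(a)] $(r,\omega)\mapsto\delta_r\omega$ is a diffeomorphism of $(-r_0,r_0)\times Y$ onto a neighborhood of $\cM$;
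\item[(b)] for $\omega\in Y$, the function $r\mapsto\Psi(\delta_r\omega)$ has negative second derivative and a critical point at $r=0$;
\item[(c)] the function $\varphi=\Psi|_Y-c$ is non-negative, and its zero set is $\cM$.
\end{itemize}
\end{prop}

\begin{proof}
The variables $v_j=u_j/\tau$ are invariant under dilation, so $R=\tau\partial_\tau$ in the coordinates $(\tau,v)$. The form $A_0$ is homogeneous of degree two. By (\ref{SMOOTH}), and because $N\tau^2\le t_0^2/N$,
$$R^l\cL=\cL+O(1/N),\qquad R^l\cA=2^l\cA+O(1/N),\qquad l=1,2,$$
with constants independent of $N$. On $\cM$ we have $\cL=2c$ and $\cA=c$. Therefore
\begin{equation}\label{NEG}
R^2\Psi=-2c+O(1/N),\qquad R(\cL-2\cA)=-2c+O(1/N)\qquad\mbox{on }\cM .
\end{equation}
Fix $N$ so that both quantities are negative.

Near $\cM$ the equation $R\Psi=0$ then defines a hypersurface transverse to $R$. Since $\cM$ is compact, (a) and (b) hold if $r_0$ is small and $Y$ is a small neighborhood of $\cM$ in this hypersurface. We may also assume that $\cA>0$ and $R(\cL-2\cA)<0$ throughout the neighborhood in (a).

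For $\omega\in\cM$, the function $\cL-2\cA$ vanishes at $\omega$, so it has opposite signs at $\delta_{\pm r_0/2}\,\omega$. After shrinking $Y$, it has opposite signs at these points for every $\omega\in Y$. Thus each $\omega\in Y$ has a dilate $\omega'=\delta_r\omega$, with $|r|<r_0/2$, at which $\cL=2\cA$. At $\omega'$, (\ref{ISO}) reads $\Psi=\cA$ and $4\cA^2\ge4c\,\cA$. Hence $\Psi(\omega')\ge c$, and (b) gives
$$\Psi(\omega)\ge\Psi(\omega')\ge c .$$
If $\Psi(\omega)=c$, then $\omega$ minimizes $\Psi|_Y$. As $R\Psi(\omega)=0$, it is a critical point of $\Psi$, so $\omega\in\cM$.
\end{proof}

\section{Trace asymptotics}\label{ASYMP}

Nothing is known about the order to which $\varphi$ vanishes, so we cannot expand the trace in powers of $k$. The following lemma takes the place of an expansion.

\begin{lem}\label{POS}
Let $Y$ be a Riemannian manifold of even dimension $d\ge2$, and put $\alpha=(d-1)/2$. Let $\varphi\ge0$ be smooth on $Y$. Suppose that its zero set $\cM$ is compact and has positive $m$-dimensional Hausdorff measure, $m\ge1$. Let $b_j\in C_0^\infty(Y)$ be real, with $b_0>0$ on $\cM$, and put
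$$F(k)=\sum_{0\le j<\alpha}(-ik)^{\alpha-j}\int_Ye^{ik\varphi}\,b_j,\qquad \operatorname{Im}k\ge0,$$
with the principal branch of the power. If $\psi\in C_0^\infty(\R)$ is real and equals $1$ near $0$, then $(\widehat\psi*F)(k)$ is not $o(k^{(m-1)/2})$ as $k\to+\infty$.
\end{lem}

\begin{proof}
Write $\beta=(m-1)/2$. We first estimate $F$ on the imaginary axis. There is a neighborhood of $\cM$ on which $\sum\lambda^{-j}b_j$ is bounded below by a positive constant for all large $\lambda$. On the rest of the supports of the $b_j$, the function $\varphi$ has a positive lower bound. Since $\varphi$ and $d\varphi$ vanish on $\cM$, we have $\varphi\le C\operatorname{dist}(\cdot,\cM)^2$ near $\cM$. By the hypothesis on Hausdorff measure, a maximal $\varepsilon$-separated subset of $\cM$ has at least $C^{-1}\varepsilon^{-m}$ points for small $\varepsilon$. So the $\varepsilon$-neighborhood of $\cM$ has volume at least $C^{-1}\varepsilon^{d-m}$. Taking $\varepsilon=\lambda^{-1/2}$, we get
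\begin{equation}\label{IMAG}
F(i\lambda)\ \ge\ C^{-1}\lambda^{\alpha-(d-m)/2}=C^{-1}\lambda^\beta\qquad(\lambda\to+\infty).
\end{equation}

Let $\mu_j$ be the push-forward of the measure $b_j\,d\mathrm{vol}$ under $\varphi$. Then $F$ is the Fourier--Laplace transform of $w=\sum_j\partial_s^{\alpha-j}\mu_j$, where $\partial_s^\nu$ denotes convolution with the distribution $s_+^{-\nu-1}/\Gamma(-\nu)$. The distribution $w$ is real, tempered and supported in $[0,\infty)$. Put $G=\widehat{\psi w}$. This function is entire and polynomially bounded in the closed upper half-plane. On the real axis,
$$G=(2\pi)^{-1}\widehat\psi*F,\qquad G(-k)=\overline{G(k)} .$$
The support of $(1-\psi)w$ lies in $[s_1,\infty)$ for some $s_1>0$. Hence $F(i\lambda)-G(i\lambda)$ is exponentially small.

Suppose that $G(k)=o(k^\beta)$ as $k\to+\infty$. Then $G(k)/(k+i)^\beta$ tends to zero at both ends of the real axis. By the Phragm\'en--Lindel\"of principle it is bounded in the upper half-plane, so it is the Poisson integral of its boundary values. It follows that $G(i\lambda)=o(\lambda^\beta)$, contrary to (\ref{IMAG}).
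\end{proof}

\section{Recovering the capacity}\label{RECOVER}

\begin{proof}[Proof of Theorem \ref{MAIN}]
Fix $N$ as in Proposition \ref{RIDGE}. Let $\theta$ be a real cutoff which equals $1$ near $\cM$ and is compactly supported in the neighborhood of Proposition \ref{RIDGE}(a). Split the amplitude in (\ref{INT}) as $\theta B+(1-\theta)B$. This gives
$$Z_g=Z^{(1)}+Z^{(2)}+O(k^{-\infty}).$$

The critical values of $\Psi$ on the support of $(1-\theta)B$ form a compact set which does not contain $c$. Let $\psi$ be supported away from this set. By the remark before Corollary \ref{PR}, $Z^{(2)}$ contributes $O(k^{-\infty})$ to $\widehat{\psi T_g}(k)$.

In $Z^{(1)}$ we use the coordinates $(r,\omega)$ and apply stationary phase in $r$ alone. By Proposition \ref{RIDGE}(b), the only critical point is $r=0$, it is non-degenerate, and its signature is $-1$ for every $\omega\in Y$. Since $ih=(-ik)^{-1}$, the result is
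$$Z^{(1)}(k)=C'e^{ikc}F(k)+O(k^{-1/2}),\qquad C'\ne0,$$
where $F$ has the form given in Lemma \ref{POS}, with $\varphi=\Psi|_Y-c$. The $b_j$ are real because $B$ is a real symbol. On $\cM$, the function $b_0$ is a positive multiple of $g(t)$ by Proposition \ref{TRACE}, so it is positive. The hypotheses on $\varphi$ hold by Proposition \ref{RIDGE}(c).

Put $\psi_c(s)=\psi(s+c)$. We have $\widehat{\psi T_g}=\widehat\psi*({\bf 1}_{[k_0,\infty)}Z_g)$. As $\widehat\psi$ is a Schwartz function and $F$ is polynomially bounded,
$$\widehat{\psi T_g}(k)=C'e^{ikc}\,(\widehat{\psi_c}*F)(k)+O(k^{-1/2})\qquad(k\to+\infty).$$
Lemma \ref{POS} now gives (\ref{LOWER}). The set $\Gamma$ contains a closed curve, so $m=1$ is always allowed. Since the support of $\psi$ may be arbitrarily small, $c\in\singsupp T_g$. By Corollary \ref{PR} it is the least singularity. Finally, convolution with a Schwartz function preserves the estimate $o(k^{(m-1)/2})$, so $Z_g$ does not satisfy this estimate either.
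\end{proof}

\begin{proof}[Proof of Corollary \ref{INV}]
Choose $g$ positive at the periods of the minimal orbits of both systems, and take $\chi$ supported below $E+\epsilon$. The function $\lambda\mapsto\chi(\lambda)\rho((\lambda-E)/h)$ has Lipschitz constant $O(h^{-1})$, and the sums (\ref{Z}) have $O(h^{-n})$ terms. Hence $Z_g(k)-Z'_g(k)\to0$. Suppose that $c(K)<c(K')$, and take $\psi$ as in Theorem \ref{MAIN}, supported below $c(K')$. Then $\psi T_g'$ is smooth by Corollary \ref{PR}, so $\widehat{\psi T_g}(k)\to0$. This contradicts (\ref{LOWER}) with $m=1$. The opposite inequality is excluded in the same way.
\end{proof}

\begin{proof}[Proof of Corollary \ref{SCH}]
The symbol $p=|\xi|^2+V(x)$ has positive definite Hessian on the convex set $\{V\le E\}\times\R^n$. Its only critical point there is its minimum, where $p<E$. Hence $p\in{\mathcal C}_E$. By Theorem \ref{MAIN} and Corollary \ref{PR}, the least action is the minimum of $\bigcup_g\singsupp T_g$. This set depends only on the eigenvalues near $E$.
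\end{proof}

\end{document}
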